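\documentclass{article}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\begin{document}
\title{Asymptotic stability of odd and vortex ground states in 3D nonlinear Schr\"odinger equation without spectral or Fermi golden rule assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the three dimensional nonlinear Schr\"odinger equation with a trapping potential and a power nonlinearity of degree $3<p<5$, for solutions which are odd in one variable or carry a vortex line of degree one. In the defocusing case we prove that every ground state in these classes is asymptotically stable, for every bounded, compactly supported potential with the appropriate symmetry. In the focusing case the same holds under the usual sufficient condition for orbital stability. The ground state can be large, with any number of internal modes and any resonances among them. No Fermi golden rule, no hypothesis on embedded or threshold eigenvalues, and no genericity is assumed. The reason is that the nonlinearity is not smooth along the nodal set of the ground state, and this singularity emits radiation which nothing else in the equation can cancel.
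\end{abstract}

\section{Introduction}
We are concerned with the large time dynamics of the nonlinear Schr\"odinger equation (NLS)
\begin{align}
i\partial_t u&=[-\Delta+V(x)]u+g(u),\qquad t\in\R,\ x\in\R^3,\label{u}\\
u(0,x)&=u_0(x),\label{ic}
\end{align}
with the nonlinearity
$$g(u)=\gamma|u|^{p-1}u,\qquad \gamma=\pm1,\quad 3<p<5 .$$
Write $x=(y,z)$, where either $y=x_1$ (the case $d=1$) or $y=x_1+ix_2$ (the case $d=2$), and $z$ denotes the remaining coordinates. We consider solutions of the form
\begin{equation}\label{class}
u(t,x)=y\,v(t,|y|,z).
\end{equation}
For $d=1$ these are the odd solutions, or equivalently all solutions of the Dirichlet problem in a half space. For $d=2$ they are the solutions with a vortex along the $x_3$ axis. Equations of this type model a trapped condensate near a hard wall, respectively around a vortex line.

Orbital stability of ground states is well understood \cite{W,GSS}. Their asymptotic stability was first proved for small solutions and potentials with one eigenvalue \cite{SW1,PW,GNT}. Kirr and M\i zrak \cite{KM} extended this to nonlinearities which are only $C^2$, including subcritical ones, and named large ground states and multiple families of bound states as the next goals. In both situations the linearized equation may have internal modes, i.e.\ localized time periodic solutions, which decay only if the nonlinearity couples them to radiation. This coupling is the nonlinear Fermi golden rule \cite{Si,BP,SW2,TY,GS}. The general theory \cite{CMi,Cu,Ba,CM1} assumes it, and also assumes the absence of embedded eigenvalues, of threshold eigenvalues and resonances, and of certain resonances among the internal frequencies. See the survey \cite{CM2}. Some of these assumptions have been verified for particular equations. For example, the golden rule has been checked close to the cubic equation on the line \cite{Ma,CM3}, and embedded eigenvalues have been excluded for the pure power equation without potential \cite{Kim}.

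In this paper we remove all of these assumptions in the classes \eqref{class}, see Theorem \ref{mt}. For the defocusing equation no hypothesis on the ground state remains. We know of no earlier result of this kind for large states with arbitrary internal modes.

The main new ingredient is Theorem \ref{th:wall}. A source does not radiate when its Fourier transform vanishes on a sphere. If the source decays exponentially, the transform then vanishes on part of the complexified sphere. The sources created by the nonlinearity behave like $|y|^{p-1}y$ along the nodal set $\{y=0\}$, all the way to infinity. We show that this makes their transform singular at a point of the complexified sphere. That point only sees the far field, so the potential cannot interfere. The idea that singular sources always radiate, and the use of complex exponentials to prove it, come from inverse scattering \cite{BPS,Bl}, where the singularity is a corner or an edge of a bounded scatterer.

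The main difficulty is to use this fact without a normal form, which is not available because $g$ is not smooth and resonances are allowed. We reduce the problem to a Liouville theorem, in the spirit of Martel and Merle \cite{MM}, and study the time spectrum of limiting trajectories, as Komech and Komech did \cite{KK}. A blow up argument, in which the frequency $\sigma$ is scaled by $\delta^\sigma$, produces a finite system of stationary equations. Theorem \ref{th:wall} shows that this system has no nontrivial solution. The double Duhamel argument which gives strong convergence is adapted from Tao \cite{T1,T2}.

The nodal set is essential. Our result does not cover the positive ground state on $\R^3$, perturbations which break the symmetry, or the powers $p\le3$, and it gives no rate of convergence.

\bigskip
\noindent{\bf Notations:} $r=|x|$, $\<x\>=(1+r^2)^{1/2}$, $\<f,h\>=\int\bar fh\,dx$, and $q'$ is the exponent dual to $q$.

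Unless stated otherwise, functions of $x$ are of the form $yv(|y|,z)$ and operators are restricted to this class. We put $(yv)^*=y\bar v$. This conjugation commutes with $\Delta$.

If $w$ depends on $t$, and $t$ is not displayed, a spatial norm of $w$ includes the supremum over $t$. We write $w=O_X(b)$ for $\|w\|_X\le Cb$.

$\spec w$ is the support of the Fourier transform of $w$ in time, with $\spec e^{-i\nu t}=\{\nu\}$. A {\em cutoff} is a Fourier multiplier in time with a real, even symbol in $C_c^\infty(\R)$.

$R(k^2)$ is convolution with $e^{-kr}/(4\pi r)$, where $k\ge0$ or $k$ is imaginary.

\section{Preliminaries. The ground state manifold.}\label{se:prelim}
Our only hypothesis on the potential is the following.

\medskip
\noindent{\bf (H1)} $V$ is real, bounded, compactly supported, and depends only on $(|y|,z)$.
\medskip

A {\em ground state} is a function $Q\in H^1$ with $Q/y>0$ which solves
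\begin{equation}\label{eq:ev}
[-\Delta+V+\omega]Q+g(Q)=0
\end{equation}
for some $\omega>0$. Then $e^{i\omega t}Q$ solves \eqref{u}. Set
$$L_-=-\Delta+V+\omega+\gamma|Q|^{p-1},\qquad L_+=L_-+\gamma(p-1)|Q|^{p-1}.$$
We fix a ground state with frequency $\omega_0$, put $\kappa=\sqrt{\omega_0}$, and assume the classical condition for orbital stability.

\medskip
\noindent{\bf (H2)} $L_+$ is invertible, and $\<L_+w,w\>>0$ for all $w\ne0$ orthogonal to $Q$.
\medskip

\begin{proposition}\label{pr:gs}
(i) If $\gamma=1$, every ground state satisfies (H2). Ground states exist whenever $\omega>0$ and $-\Delta+V+\omega$ has negative spectrum.

(ii) Under (H2) the ground state is orbitally stable in $H^1$. It lies on a $C^2$ branch $Q_\omega$ of ground states with $\frac{d}{d\omega}\|Q_\omega\|_2^2\neq0$. Uniformly for $\omega$ near $\omega_0$,
\begin{equation}\label{Qb}
C^{-1}\le \frac{|Q_\omega(x)|}{|y|\<x\>^{-2}e^{-\sqrt\omega\, r}}\le C,
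\end{equation}
and $\partial_\omega Q_\omega$, $\partial_\omega^2 Q_\omega$ are $O(e^{-3\kappa r/4})$.
\end{proposition}

{\bf Proof:} We recall the standard arguments. The map $yv\mapsto v$ turns $\Delta$ into the Laplacian of $\R^{d+2}\times\R^{3-d}=\R^5$, acting on functions radial in the first factor. Since $Q/y>0$ and $L_-Q=0$, we have $L_-\ge0$ and $\ker L_-=\C Q$. If $\gamma=1$, then $L_+>L_-$ and the essential spectrum of $L_+$ is $[\omega,\infty)$, so (H2) holds. Existence follows by minimizing the coercive functional whose Euler--Lagrange equation is \eqref{eq:ev}.

Orbital stability is proved in \cite{W,GSS}. The implicit function theorem gives the branch, and $Q_\omega/y$ stays positive because it spans the lowest eigenspace of $L_-$. We have $L_+\partial_\omega Q=-Q$, so $\<\partial_\omega Q,Q\>=0$ would contradict (H2). The maximum principle gives exponential decay of $Q_\omega$ and of its derivatives in $\omega$. For \eqref{Qb}, use Harnack's inequality in $\R^5$ and the barriers $\Gamma(x)(1\pm e^{-\epsilon r})$, where $\Gamma$ is the fundamental solution of $-\Delta+\omega$ in $\R^5$. $\Box$

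\medskip
We next fix the function spaces. Let $q_1=p+1\in(4,6)$, let $q_2>6$ be close to $6$, and
$$X=L^{q_1}+L^{q_2},\quad Y=L^{q_1'}\cap L^{q_2'},\quad \cH=e^{\kappa r/4}L^2,\quad Y_0=e^{-\kappa r/2}L^2 .$$
Then $Y_0\subset Y$ and $X\subset\cH$. By the dispersive estimate, the retarded and advanced operators
$$G^\omega_\pm f(t)=-i\int_{\mp\infty}^te^{i(t-s)(\Delta-\omega)}f(s)\,ds$$
satisfy $\|G^\omega_\pm f\|_X\le C\|f\|_Y$. They commute with cutoffs. If $w$ is bounded in $L^1\cap L^2$ and $f=(i\partial_t+\Delta-\omega)w$ is bounded in $Y$, then $w=G_\pm^\omega f$. An identity containing $G_\pm$ is always meant for both signs.

\begin{lemma}\label{le:nl}
There is $m\in(2,p-1)$ such that, on bounded subsets of $L^2\cap L^6$,
$$\||w|^p\|_Y\le C\|w\|_X^m,\qquad \|g(w_1)-g(w_2)\|_Y\le C\|w_1-w_2\|_X .$$
\end{lemma}

{\bf Proof:} Split $w$ into two pieces with disjoint supports, whose norms in $L^{q_1}$ and $L^{q_2}$ are at most $C\|w\|_X$. Estimate each piece in $L^{pq_1'}$ and $L^{pq_2'}$ by interpolation with $L^2$. The smallest power of $\|w\|_X$ obtained for $|w|^p$ is $(\frac p2-1+\frac1{q_2})/(\frac12-\frac1{q_2})$. As $q_2\to6$ it tends to $(3p-5)/2>2$. The second bound is H\"older's inequality, because $|w_j|^{p-1}$ is bounded in $L^1\cap L^{(p+1)/(p-1)}$. $\Box$

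\medskip
Write $S(u)=Vu+g(u)$. The derivative of $S$ at $Q_\omega$ is the real linear operator
$$\V_\omega w=Vw+\gamma|Q_\omega|^{p-1}\Big(\frac{p+1}2w+\frac{p-1}2w^*\Big).$$
A solution $U$ which stays $H^1$ close to the orbit $\mathcal O=\{e^{i\theta}Q_{\omega_0}:\theta\in\R\}$ has the usual decomposition
\begin{equation}\label{dc}
U=e^{i\vartheta(t)}(Q_{\varpi(t)}+\eta),\qquad \Re\<\eta,Q_\varpi\>=\Im\<\eta,\partial_\omega Q_\varpi\>=0,
\end{equation}
with $C^1$ functions $\vartheta,\varpi$. Substitution in \eqref{u} and Lemma \ref{le:nl} give
\begin{gather}
(i\partial_t+\Delta-\dot\vartheta)\eta=\V_\varpi\eta+(\dot\vartheta-\varpi)Q_\varpi-i\dot\varpi\,\partial_\omega Q_\varpi+O_Y(\|\eta\|_X^2),\label{eq:eta}\\
|\dot\vartheta-\varpi|+|\dot\varpi|\le C\|\eta(t)\|_\cH+C\|\eta(t)\|_X^2.\label{mod}
\end{gather}

Finally, a solution $U\in L^\infty(\R,H^1)$ of \eqref{u} is called {\em non-radiative} if
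$$U=G^0_+S(U)=G^0_-S(U).$$
The standing waves $e^{i\omega t}Q_\omega$ are non-radiative.

\section{Main Result}\label{se:main}
\begin{theorem}\label{mt}
Let $3<p<5$, assume (H1), and let $Q_{\omega_0}$ be a ground state satisfying (H2). There exists $\varepsilon_0>0$ such that, for all $u_0$ of the form \eqref{class} with
$$\|u_0-Q_{\omega_0}\|_{H^1}\le\varepsilon_0,$$
the solution of \eqref{u}--\eqref{ic} is global and converges to a ground state plus a free wave.

More precisely, there are $\omega_\pm$ near $\omega_0$, $u_\pm\in H^1$, and a $C^1$ function $\vartheta$ with $\dot\vartheta(t)\to\omega_\pm$ as $t\to\pm\infty$, such that
$$\lim_{t\to\pm\infty}\|u(t)-e^{i\vartheta(t)}Q_{\omega_\pm}-e^{it\Delta}u_\pm\|_{H^s}=0\qquad\text{for all }0\le s<1 .$$
\end{theorem}

\begin{corollary}
If $\gamma=1$ and $3<p<5$, the conclusion holds for every potential satisfying (H1) and every ground state.
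\end{corollary}

\begin{remark}
Embedded eigenvalues of the linearized operator are proved not to exist, see Lemma \ref{le:emb}. Threshold eigenvalues, multiple eigenvalues and resonances between internal frequencies are allowed. Theorem \ref{th:fgr} takes the place of the Fermi golden rule.
\end{remark}

The theorem rests on the following two statements.

\begin{theorem}\label{th:liou}
There is $\varepsilon_1>0$ such that every non-radiative solution with $\sup_t{\rm dist}_{H^1}(U(t),\mathcal O)\le\varepsilon_1$ equals $e^{i(\omega t+\theta)}Q_\omega$ for some constants $\theta$ and $\omega$.
\end{theorem}

\begin{lemma}\label{le:loc}
If a solution $u$ stays sufficiently close to $\mathcal O$ in $H^1$ for $t\ge0$, then $S(u)=S_1+S_2$, where
$$\|\<x\>^{3/4}S_1\|_{L^1}+\|S_1\|_{L^{q_1'}}\le C,\qquad S_2\in L^2([0,\infty),L^{6/5}).$$
If $u$ is non-radiative and close to $\mathcal O$ for all $t\in\R$, the first bound holds on $\R$ with $S_1=S(u)$. The constant $C$ does not depend on $u$.
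\end{lemma}
The lemma is proved in Section \ref{se:lin}.

\medskip
\noindent{\bf Proof of Theorem \ref{mt}} Local well posedness, uniqueness in $L^\infty_{loc}H^1$ and the conservation laws are classical \cite[Chapter 4]{Caz}. By orbital stability, $u$ is global and stays as close to $\mathcal O$ as we wish. The map $u\mapsto u^*(-t)$ reverses time, so we only consider $t\to+\infty$.

Since $S(u)$ is bounded in $L^1$ and $\|e^{it\Delta}\|_{L^1\to L^\infty}\le Ct^{-3/2}$, the function $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$, and
\begin{equation}\label{duh}
u(t)=e^{it\Delta}u_0-i\int_0^te^{i(t-s)\Delta}S(u)\,ds=e^{it\Delta}u_++i\int_t^\infty e^{i(t-s)\Delta}S(u)\,ds .
\end{equation}
Let $t_n\to\infty$. Along a subsequence, $u(t_n+\cdot)$ converges to a solution $U$ close to $\mathcal O$, weakly in $H^1$ for each $t$ and strongly in $L^q_{loc}$ for $q<6$. Test \eqref{duh} against a function in $C_c^\infty$ and use dominated convergence. The free terms tend to zero, so $U$ is non-radiative. By Theorem \ref{th:liou}, $U(0)=e^{i\theta}Q_\omega$.

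It remains to show that no mass is lost in this limit. Define
$$\mathcal B(f)=-\int_0^\infty\!\!\int_{-\infty}^0\<f(s),e^{i(s-s')\Delta}f(s')\>\,ds'\,ds .$$
Our functions are odd under $y\mapsto-y$. Hence the kernel of $e^{i\tau\Delta}$ can be antisymmetrized, which gains a factor $(|x||x'|/\tau)^{2/3}$. Therefore
\begin{equation}\label{ker}
|\<f,e^{i\tau\Delta}h\>|\le C\begin{cases}\tau^{-13/6}\|\<x\>^{2/3}f\|_{L^1}\|\<x\>^{2/3}h\|_{L^1},&\tau>0,\\ \tau^{-1}\|f\|_{L^{q_1'}}\|h\|_{L^{q_1'}},&0<\tau\le1,\end{cases}
\end{equation}
and $\mathcal B$ converges absolutely on the sources $S_1$ of Lemma \ref{le:loc}. Pairing the advanced and the retarded formula, we get, for every non-radiative $U$ close to $\mathcal O$,
\begin{equation}\label{mass}
\|U(0)\|_2^2=\mathcal B(S(U)).
\end{equation}

Let $v(t)=u(t)-e^{it\Delta}u_+$. By the endpoint Strichartz estimate \cite{KT}, $\int_0^\infty e^{-is\Delta}S_2\,ds$ converges in $L^2$. So for some $\psi\in L^2$, up to errors which tend to zero in $L^2$,
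$$v(t)=i\int_t^\infty e^{i(t-s)\Delta}S_1\,ds\quad\text{and}\quad v(t)=e^{it\Delta}\psi-i\int_0^te^{i(t-s)\Delta}S_1\,ds .$$
Pair the two formulas and use $e^{-it\Delta}v(t)\rightharpoonup0$. With $S_1=0$ for negative times, we obtain
$$\|v(t_n)\|_2^2=\mathcal B(S_1(t_n+\cdot))+o(1).$$
Now $S_1(t_n+\cdot)\to S(U)$ in $L^1_{loc}(\R\times\R^3)$, and the weight $\<x\>^{3/4}$ gives tightness. By \eqref{ker} and \eqref{mass}, $\|v(t_n)\|_2\to\|U(0)\|_2$. Since $v(t_n)\rightharpoonup U(0)$, the convergence is strong in $L^2$.

On the other hand, $\|v(t)\|_2^2\to\|u_0\|_2^2-\|u_+\|_2^2$. This determines $\|Q_\omega\|_2$, so $\omega=\omega_+$ does not depend on the sequence. The parameters in \eqref{dc} are weakly continuous functions of $u(t)$. Hence $\varpi(t)\to\omega_+$ and $v(t)-e^{i\vartheta(t)}Q_{\omega_+}\to0$ in $L^2$. Interpolation gives the convergence in $H^s$, and \eqref{mod} gives $\dot\vartheta\to\omega_+$. $\Box$

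\medskip
\noindent{\bf Proof of Theorem \ref{th:liou}} Suppose there are non-radiative solutions $U_n$, which are not standing waves, whose distance to $\mathcal O$ tends to zero. We omit the index $n$, take it large, and pass to subsequences freely. Constants do not depend on $n$. With the decomposition \eqref{dc}, put $a=\|\eta\|_X$. Then $a\to0$, and $a>0$ by \eqref{mod}.

\smallskip
{\bf Step 1. The frequency is almost constant.} Choose $\omega=\omega_n$ with $\|Q_\omega\|_2=\|U\|_2$. We claim that for some $c\in(0,1/12)$,
\begin{equation}\label{freq}
\sup_t|\varpi(t)-\omega|\le Ca^c .
\end{equation}
Given $t_0$, let $U'=e^{i\vartheta(t_0)+i\varpi(t_0)(t-t_0)}Q_{\varpi(t_0)}$. By \eqref{mod} and Lemma \ref{le:nl}, the difference $f=S(U)-S(U')$ satisfies $\|f(t)\|_Y\le Ca\<t-t_0\>^2$. Interpolation with the bound of Lemma \ref{le:loc} gives, for $c$ small,
$$\|\<x\>^{2/3}f(t)\|_{L^1}+\|f(t)\|_{L^{q_1'}}\le Ca^c\<t-t_0\>^{2c}.$$
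Apply \eqref{mass} at time $t_0$ to $U$ and $U'$, and use \eqref{ker}. The masses of $Q_\omega$ and $Q_{\varpi(t_0)}$ differ by $O(a^c)$, which proves \eqref{freq}.

From now on
$$u=e^{-i\omega t}U,\qquad \theta_0=\vartheta-\omega t,\qquad G_\pm=G_\pm^\omega,$$
so that $u=G_\pm S(u)$ and $|\dot\theta_0|\le Ca^c$.

\smallskip
{\bf Step 2. The scale $\delta$.} Let $\Lambda\subset(0,\omega_0]$ be the finite set of Theorem \ref{th:spec}, and let $\lambda_1=\min\Lambda$. Since $m>2$ and $p>3$, we can fix $0<\kappa_3<\kappa_2<\kappa$ and $0<\sigma_1\le c\lambda_1/4$ such that $\bar\sigma=2\omega_0+2\sigma_1$ satisfies
\begin{equation}\label{par}
m\kappa_3^2>\bar\sigma,\qquad p\kappa-\bar\sigma/\kappa_2>\kappa .
\end{equation}
Let $\sigma_1<\sigma_2<\dots$ be the finite sums of elements of $\Lambda\cup\{\sigma_1\}$, with repetitions allowed. Then $\sigma_2=2\sigma_1$, $\sigma_{k+1}\le\sigma_k+\sigma_1$, and $\sigma_J=2\omega_0$ for some $J$. Put $\sigma_0=\min_{1\le j\le J+1}(\sigma_{j+1}-\sigma_j)$, fix an integer $K\ge\bar\sigma/\sigma_1$, and set $\epsilon_k=(K+3)^k\epsilon$. We take $\epsilon$ so small that $\epsilon_{J+2}<\sigma_0/4$, and that Lemma \ref{le:pt} applies with $\epsilon'=\epsilon_{J+2}$ and $\sigma=\sigma_1,\dots,\sigma_J$.

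For $\lambda\in\Lambda\cup\{0\}$, let $P_\lambda$ be a cutoff whose symbol is $1$ near $\pm\lambda$ and is supported within $\epsilon$ of these points. Define
$$\delta=\max_{\lambda\in\Lambda}\|P_\lambda u\|_\cH^{1/\lambda}.$$
By Step 1, $\delta\to0$. We claim that
\begin{equation}\label{ad}
a\le C\max_{\lambda\in\Lambda}\|P_\lambda u\|_\cH\le C\delta^{\lambda_1}.
\end{equation}

Suppose the first inequality fails. The function $e^{i\theta_0}\eta$ is $G_\pm$ of $e^{i\theta_0}$ times the right side of \eqref{eq:eta}. With \eqref{mod} this gives $a\le C\|\eta\|_\cH$. After a time translation and a change of phase, $\|\eta(0)\|_\cH\ge a/C$ and $\vartheta(0)=0$. By Lemma \ref{le:cpt} and the Arzel\`a--Ascoli theorem, locally uniformly in $t$,
$$\frac\eta a\to\eta_\infty\not\equiv0,\qquad\frac{\vartheta(t)-\varpi(0)t}{a}\to A(t),\qquad\frac{\varpi(t)-\varpi(0)}a\to B(t).$$
Here $\eta_\infty$ is bounded in $X$ and satisfies the orthogonality conditions in \eqref{dc}. The functions $B'$ and $A'-B$ are bounded. With $Q=Q_{\omega_0}$,
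$$\eta_\infty=G_\pm^{\omega_0}[\V_{\omega_0}\eta_\infty+(A'-B)Q-iB'\partial_\omega Q].$$

The function $w=\eta_\infty+iAQ+B\partial_\omega Q$ is the limit of $(e^{-i\varpi(0)t}U-Q_{\varpi(0)})/a$, and these quotients are $O(\<t\>^2)$ in $X$. Thus $P_\lambda w=\lim P_\lambda u/a=0$ for $\lambda\in\Lambda$. If the symbol of a cutoff $P$ vanishes near zero, then $PA$, $PB$ and $Pw$ are bounded, and $Pw=G^{\omega_0}_\pm\V_{\omega_0}Pw$. Theorem \ref{th:spec} gives $Pw=0$.

So $\spec w\subset\{0\}$, and $w$ is a polynomial in $t$. By the orthogonality conditions, so are $A$, $B$ and $\eta_\infty$. Being bounded, $\eta_\infty$ is constant. Write $\eta_\infty=\eta_1+i\eta_2$ with $\eta_j^*=\eta_j$. Then
$$L_+\eta_1=-(A'-B)Q,\qquad L_-\eta_2=B'\partial_\omega Q,$$
and in particular $\eta_j\in H^2$. Pairing the second equation with $Q$ gives $B'=0$. Hence $\eta_2$ is a multiple of $Q$, and $\eta_1$ is a multiple of $\partial_\omega Q$. Orthogonality forces $\eta_\infty=0$. This contradiction proves \eqref{ad}.

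\smallskip
{\bf Step 3. Expansion in powers of $\delta$.} In this step $Q=Q_\omega$. By \eqref{ad}, $a^c\le C\delta^{4\sigma_1}$. Let $\theta$ be a mollification of $\theta_0$ on the time scale $\delta^{-\sigma_1}$. Then
\begin{equation}\label{start}
u=e^{i\theta}Q+O_X(\delta^{3\sigma_1}),\qquad|\partial_t^j\theta|\le C_j\delta^{(3+j)\sigma_1},\quad j\ge1 .
\end{equation}
In particular, up to an error $O(\delta^\infty)$, the functions $\dot\theta e^{i\theta}$ and $e^{ij\theta}$, for fixed $j\in\mathbb Z$, have spectrum in $[-\epsilon,\epsilon]$. Put
$$\V^\theta w=e^{i\theta}\V_\omega(e^{-i\theta}w),\qquad Y_1=e^{-(\kappa-\sigma_1/\kappa)r}L^4 .$$
We prove the following statement by induction for $2\le k\le J+1$.

\smallskip
\noindent$(I_k)$\quad {\em There are $f_j$, $1\le j<k$, with $\|f_j\|_{Y_1}\le C\delta^{\sigma_j}$ and $\spec f_j\subset\{|\nu|\le\sigma_j+\epsilon_k\}$, such that}
$$u=e^{i\theta}Q+\sum_{j<k}u_j+\rho,\qquad u_j=G_+f_j,\qquad\|\rho\|_X\le C\delta^{\sigma_k}.$$

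By \eqref{start}, $(I_2)$ holds with $f_1=0$. Assume $(I_k)$. Lemma \ref{le:pt} gives
\begin{equation}\label{uj}
|u_j|\le C|Q|Z^{\sigma_j},\qquad Z=\delta e^{r/\kappa_2}.
\end{equation}
Let $h=u-\rho$ and $w_j=e^{-i\theta}u_j/Q$. Where $\sum|w_j|<1$,
\begin{equation}\label{tay}
g(h)=e^{i\theta}g(Q)\Big(1+\sum w_j\Big)^{\frac{p+1}2}\Big(1+\sum\bar w_j\Big)^{\frac{p-1}2}.
\end{equation}
Give $w_j$ and $\bar w_j$ the weight $\sigma_j$. For $j\le k$, let $N_j$ be the sum of the terms of the Taylor series of \eqref{tay} which have degree at least two and weight $\sigma_j$. We regard $N_j$ as a function on all of $\R^3$. It satisfies $|N_j|\le C|Q|^pZ^{\sigma_j}$, so $\|N_j\|_{Y_1}\le C\delta^{\sigma_j}$ by \eqref{par}. Each of its terms has degree at most $K$. Hence, up to $O(\delta^\infty)$, both $N_j$ and $\V^\theta u_j$ have spectrum in $\{|\nu|\le\sigma_j+(K+1)\epsilon_k\}$.

We claim that
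\begin{equation}\label{exp}
S(u)=e^{i\theta}S(Q)+\sum_{j<k}(\V^\theta u_j+N_j)+\V^\theta\rho+N_k+O_Y(\delta^{\sigma_{k+1}}).
\end{equation}
The terms containing $V$ are exact. For the others we split space at $r=L$, where $L=\kappa_3\log(1/\delta)$.

For $r\le L$ we have $Z\to0$ uniformly, so the Taylor remainder in \eqref{tay} is at most $C|Q|^pZ^{\sigma_{k+1}}$. By \eqref{par} this is $O_Y(\delta^{\sigma_{k+1}})$. Moreover,
$$|g(u)-g(h)-Dg(e^{i\theta}Q)\rho|\le C(|h-e^{i\theta}Q||\rho|+|\rho|^2+|\rho|^p).$$
By \eqref{start} and $(I_k)$, $\|h-e^{i\theta}Q\|_X\le C\delta^{2\sigma_1}$. H\"older's inequality on the ball bounds the $Y$ norm of the right side by $CL^C\delta^{\sigma_k+2\sigma_1}\le C\delta^{\sigma_{k+1}}$.

For $r>L$ we estimate each term separately. The functions $Q$ and $u_j$ are $O_X(\delta^{\kappa_3^2})$ there. For $u_j$ this follows from \eqref{uj} if $\sigma_j<\kappa_3^2$, and from $\|u_j\|_X\le C\delta^{\sigma_j}$ otherwise. Lemma \ref{le:nl} and \eqref{par} give
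$$\|1_{r>L}\,g(u)\|_Y\le C(\delta^{m\sigma_k}+\delta^{m\kappa_3^2})\le C\delta^{\sigma_{k+1}}.$$
In this region the explicit terms on the right side of \eqref{exp} are $O_Y(\delta^{(p-1)\kappa_3^2})$, which is also admissible. This proves \eqref{exp}.

Now suppose $k\le J$. Let $P$ be a cutoff whose symbol is $1$ for $|\nu|\le\sigma_k+(K+2)\epsilon_k$ and $0$ for $|\nu|\ge\sigma_k+\epsilon_{k+1}$. Put
$$\rho'=(1-P)u=(1-P)\rho+O_X(\delta^\infty).$$
The commutator of $P$ and $\V^\theta$ is $O(\sup|\dot\theta|)$ from $X$ to $Y$. So \eqref{exp} gives
\begin{equation}\label{high}
(1-P)S(u)=\V^\theta\rho'+O_Y(\delta^{\sigma_{k+1}}),\qquad\rho'=G_\pm(1-P)S(u).
\end{equation}
For $\lambda\le\sigma_k$ we have $P_\lambda\rho'=0$. For $\lambda\in\Lambda$ with $\lambda>\sigma_k$ we have $\|P_\lambda\rho'\|_\cH\le C\delta^\lambda\le C\delta^{\sigma_{k+1}}$, by the definition of $\delta$. Theorem \ref{th:lin} therefore yields $\|\rho'\|_X\le C\delta^{\sigma_{k+1}}$, and so
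$$(1-P)(\V^\theta\rho+N_k)=O_Y(\delta^{\sigma_{k+1}}).$$

Apply $G_+$ to \eqref{exp}, noting that $G_+(e^{i\theta}S(Q))=e^{i\theta}Q+G_+(\dot\theta e^{i\theta}Q)$. We obtain $(I_{k+1})$ with the following new sources. We take $f_k=P(\V^\theta\rho+N_k)$. For $j<k$ we take $\V^\theta u_j+N_j$, add $\dot\theta e^{i\theta}Q$ if $j=1$, and cut the spectrum off at $\sigma_j+\epsilon_{k+1}$. This last operation costs only $O(\delta^\infty)$.

\smallskip
{\bf Step 4. The limit.} We use $(I_{J+1})$, and \eqref{exp} with $k=J+1$. After a time translation and a change of phase we may assume that $\theta(0)=0$ and
\begin{equation}\label{nontriv}
\|P_\lambda u(0)\|_\cH\ge\delta^\lambda/2\quad\text{for some fixed }\lambda\in\Lambda .
\end{equation}
By Lemma \ref{le:pt}, $u_j/\delta^{\sigma_j}$ converges locally uniformly to a bounded function $v_j$, for $j\le J$. It satisfies $|v_j|\le C|Q_{\omega_0}|e^{\sigma_jr/\kappa_2}$ and $\spec v_j\subset\{|\nu|\le\sigma_j+\sigma_0/4\}$.

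Let $P$ be any cutoff with symbol supported in $\{|\nu|>\sigma_j-\sigma_0/2\}$. Up to $O(\delta^\infty)$, it annihilates all terms of weight less than $\sigma_j$. Divide $Pu=G_\pm PS(u)$ by $\delta^{\sigma_j}$ and pass to the limit:
\begin{equation}\label{lim}
Pv_j=G^{\omega_0}_\pm[\V_{\omega_0}Pv_j+PN_j(v_1,\dots,v_{j-1})].
\end{equation}
Here $N_j$ is formed with $\theta=0$ and $Q=Q_{\omega_0}$. We claim that, with $\sigma=\sigma_j$,
\begin{equation}\label{top}
v_j=e^{-i\sigma t}\xi_\sigma+e^{i\sigma t}\zeta_\sigma^*+v_j',\qquad\spec v_j'\subset\{|\nu|\le\sigma-\sigma_0/2\}.
\end{equation}
Suppose this holds for smaller indices. A product of total weight $\sigma$ has frequency above $\sigma-\sigma_0/2$ in absolute value only if every factor contributes its extreme frequency, all with the same sign. Hence $\spec PN_j\subset\{\pm\sigma\}$. By Theorem \ref{th:spec}, $\spec Pv_j\subset\{\pm\sigma\}\cup\pm\Lambda$. No element of $\Lambda$ other than $\sigma$ lies within $\sigma_0/2$ of $\sigma$. Since $v_j$ is bounded, \eqref{top} follows.

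The components of \eqref{lim} at the frequencies $\pm\sigma$ are exactly the equations \eqref{sys}--\eqref{src} of the Appendix. For $\sigma>\omega_0$, the equality of the retarded and advanced formulas says that $\hat f_\sigma$ vanishes on the sphere of radius $\sqrt{\sigma-\omega_0}$. By Theorem \ref{th:fgr}, all $\xi_\sigma$ and $\zeta_\sigma$ vanish.

But if $\lambda=\sigma_j$, then $P_\lambda u/\delta^\lambda\to P_\lambda v_j=e^{-i\lambda t}\xi_\lambda+e^{i\lambda t}\zeta_\lambda^*$ in $\cH$. This contradicts \eqref{nontriv}. $\Box$

\section{Linear Estimates}\label{se:lin}
We begin with a compactness property of the free propagator.

\begin{lemma}\label{le:cpt}
If $\omega_n\to\omega_0$ and $f_n\to f$ weak-$*$ in $L^\infty(\R,Y_0)$, then $G_\pm^{\omega_n}f_n\to G_\pm^{\omega_0}f$ in $\cH$, locally uniformly in $t$.
\end{lemma}

{\bf Proof:} For $s\ne0$ the operator $e^{is\Delta}:Y_0\to\cH$ is Hilbert--Schmidt and depends continuously on $s$. Its operator norm is at most $C\<s\>^{-3/2}$. So, as a function of $s$, it can be approximated in $L^1$ by step functions with values in the finite rank operators. For such kernels the assertion is clear. $\Box$

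\begin{theorem}\label{th:spec}
There is a finite set $\Lambda\subset(0,\omega_0]$, containing $\omega_0$, with the following property. Let $w$ be bounded in $\cH$, let $f$ be bounded in $Y_0$, and let
$$w=G_\pm^{\omega_0}[\V_{\omega_0}w+f].$$
If $f=0$, then $\spec w\subset\{0\}\cup\pm\Lambda$. If $\spec f\subset\{\pm\sigma\}$, then $\spec w\subset\{0,\pm\sigma\}\cup\pm\Lambda$.
\end{theorem}

{\bf Proof:} The retarded equation for the pair $(w,w^*)$ is a convolution equation in time with an integrable kernel. Its symbol, acting on $\cH^2$, is
$$T(\nu)=I+\begin{pmatrix}(-\Delta+\omega_0-\nu)^{-1}&0\\0&(-\Delta+\omega_0+\nu)^{-1}\end{pmatrix}\mathbb V,$$
where the real axis is approached from above and
$$\mathbb V=V+\frac\gamma2|Q_{\omega_0}|^{p-1}\begin{pmatrix}p+1&p-1\\p-1&p+1\end{pmatrix}.$$
The operator $\mathbb V$ maps $\cH^2$ into $Y_0^2$. Convolution with $e^{-kr}/r$ is compact from $Y_0$ to $\cH$, and analytic in $k$ for $\Re k>-\kappa/4$. Hence $T-I$ is compact and continues analytically across the real axis. Near $\nu=\pm\omega_0$ it is analytic in $\sqrt{\omega_0\mp\nu}$. It is small when $\Im\nu$ is large. By the analytic Fredholm theorem, the set $\mathcal Z$ of real $\nu$ at which $T(\nu)$ is not invertible is locally finite. Let
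$$\Lambda=\{\omega_0\}\cup\{|\nu|:\ \nu\in\mathcal Z,\ 0<|\nu|<\omega_0\}.$$

Since $T^{-1}$ is smooth outside $\mathcal Z\cup\{\pm\omega_0\}$, the spectrum of $w$ lies in the locally finite set $\mathcal Z\cup\{\pm\omega_0\}\cup\pm\spec f$. Let $\nu>\omega_0$ with $\pm\nu\notin\spec f$. As $w$ is bounded, its component at the frequencies $\pm\nu$ has the form $e^{-i\nu t}\xi+e^{i\nu t}\zeta^*$. The pair $(\xi,\zeta)$ solves \eqref{linsys} with $\sigma=\nu$. The retarded and advanced formulas agree, so the Fourier transform of the first source in \eqref{linsys} vanishes on the sphere of radius $\sqrt{\nu-\omega_0}$. By Lemma \ref{le:emb}, $\xi=\zeta=0$. $\Box$

\begin{theorem}\label{th:lin}
Let $\omega_n\to\omega_0$ and $\sup_t|\dot\theta_n|\to0$. Let $w_n$ be bounded in $X$ for each $n$, and
$$w_n=G_\pm^{\omega_n}[e^{i\theta_n}\V_{\omega_n}(e^{-i\theta_n}w_n)+f_n].$$
Then, for large $n$,
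$$\|w_n\|_X\le C\|f_n\|_Y+C\sum_{\lambda\in\Lambda\cup\{0\}}\|P_\lambda w_n\|_\cH .$$
\end{theorem}

{\bf Proof:} Otherwise we may assume that $\|w_n\|_X=1$, while $\|f_n\|_Y$ and all $\|P_\lambda w_n\|_\cH$ tend to zero. The equation gives $1\le C\|w_n\|_\cH+o(1)$. After a time translation and a change of phase, $\|w_n(0)\|_\cH\ge1/C$ and $\theta_n(0)=0$. By Lemma \ref{le:cpt}, a subsequence converges to some $w\not\equiv0$ with $w=G_\pm^{\omega_0}\V_{\omega_0}w$. Also $P_\lambda w=0$ for all $\lambda\in\Lambda\cup\{0\}$. This contradicts Theorem \ref{th:spec}. $\Box$

\begin{lemma}\label{le:pt}
Let $\sigma\ge\sigma_1$, and let $\epsilon'$ and $|\omega-\omega_0|$ be small. If $\|f\|_{Y_1}\le1$ and $\spec f\subset\{|\nu|\le\sigma+\epsilon'\}$, then $w=G_+^\omega f$ and its first derivatives are uniformly bounded, and
$$|w|\le C|Q_\omega|e^{\sigma r/\kappa_2}.$$
\end{lemma}

{\bf Proof:} The function $w$ is bounded in $X$ and has compact spectrum, so all its time derivatives are bounded in $X$. Hence $\Delta w$ and $\Delta\partial_tw$ are uniformly locally in $L^4$, and $w$ is bounded in $C^1$. Since $w$ vanishes on $\{y=0\}$, we get $|w|\le C\min(|y|,1)$. By \eqref{Qb} this proves the claim if $\sigma>\kappa\kappa_2$.

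If $\sigma\le\kappa\kappa_2$, choose $k$ with
$$\kappa-\sigma/\kappa_2<k<\kappa-\sigma/\kappa\le\min\{\kappa-\sigma_1/\kappa,\sqrt{\omega_0-\sigma}\}.$$
For $|\nu|\le\sigma+2\epsilon'$, the resolvent $R(\omega-\nu)$ is a smooth family of bounded operators on $e^{-kr}L^4$. After multiplication by a cutoff, its kernel in time is integrable. So $w$ is bounded in $e^{-kr}L^4$. The same local elliptic estimate gives $|w|\le C\min(|y|,1)e^{-kr}$, and \eqref{Qb} finishes the proof. $\Box$

\medskip
\noindent{\bf Proof of Lemma \ref{le:loc}} Here the auxiliary functions need not be symmetric. We compute incoming waves from the past and outgoing waves from the future. For each of the six coordinate directions $e$, let $\Pi^e_\pm$ be the Fourier projection onto $\{\pm e\cdot\xi>0\}$. Let $\chi_e$ be the indicator function of the cone $\{e\cdot x=\max_j|x_j|\}$. Put
$$K^e(t)=\begin{cases}-i\Pi_-^ee^{it\Delta},&t>0,\\ i\Pi_+^ee^{it\Delta},&t<0,\end{cases}\qquad \mathcal Gf=\sum_e\chi_e\,K^e*_tf .$$
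Extend $S(u)$ by zero to $t<0$. The two formulas in \eqref{duh} give, for $t\ge0$,
$$u=u^{lin}+\mathcal GS(u),\qquad u^{lin}=\sum_e\chi_ee^{it\Delta}(\Pi_-^eu_0+\Pi_+^eu_+).$$
For a non-radiative solution this holds on $\R$, with $u^{lin}=0$ and without truncation of $S(u)$.

The kernel of $K^e$ is a two dimensional Schr\"odinger kernel times an incomplete Fresnel integral. So $|K^e(t,x)|\le C|t|^{-3/2}$. For $e\cdot x>0$ the phase of the Fresnel integral has a monotone derivative of size at least $e\cdot x$, and therefore $|K^e(t,x)|\le C|t|^{-1}(e\cdot x)^{-1}$. Interpolate with the $L^2$ bound. As an operator from $L^{30/29}(e\cdot x<R/4)$ to $L^{30}(e\cdot x>R/2)$, $K^e(t)$ has norm at most
$$C\min\{|t|^{-7/5},|tR|^{-14/15}\},$$
whose integral in $t$ is $O(R^{-4/5})$.

Let $X_\infty=L^{q_1}+L^\infty$ and $Y_\infty=L^{q_1'}\cap L^1$. It follows that $\mathcal G$ maps $L^\infty_tY_\infty$ to $L^\infty_tX_\infty$, and that for $R\ge1$,
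$$\|1_{r>R}\,\mathcal Gf\|_{X_\infty}\le C\|1_{r>R/4}f\|_{Y_\infty}+CR^{-4/5}\|f\|_{Y_\infty}.$$
Hence $\mathcal G$ is also bounded between the weighted versions of these spaces, with norms $\sup_{R\ge0}\<R\>^{4/5}\|1_{r>R}\cdot\|$. By \cite{KT}, it maps $L^2_tL^{6/5}$ to $L^2_tL^6$, and $u^{lin}\in L^2_tL^6$.

Write $S(u)=S_0+Wu$, with $W=\gamma|u|^{p-1}1_{r>R_0}$ and $R_0$ large. Then $S_0$ is supported in a fixed ball and is bounded in $Y_\infty$. Since $u$ is close to $\mathcal O$, the function $W$ is small in $L^1\cap L^{(p+1)/(p-1)}$, hence also in $L^{3/2}$. So $\mathcal GW$ is a contraction on $L^\infty_tX_\infty$, on its weighted version, and on $L^2_tL^6$. The Neumann series gives $u=u'+u''$, where $u'=(1-\mathcal GW)^{-1}\mathcal GS_0$ is in the weighted space and $u''=(1-\mathcal GW)^{-1}u^{lin}\in L^2_tL^6$. Take $S_1=S_0+Wu'$ and $S_2=Wu''$, projected onto the class \eqref{class}. $\Box$

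\section{Appendix}\label{se:ap}
In this section $Q=Q_{\omega_0}$, and all functions are independent of time.

\subsection{Sources which do not radiate}
We say that $f$ has {\em rate} $\mu$ if $|f|\le C_{\mu'}\min(|y|,1)e^{-\mu'r}$ for every $\mu'<\mu$. In that case
$$\tilde f(\alpha)=\int f(x)e^{\alpha\cdot x}dx$$
is holomorphic in the tube $\{\alpha\in\C^3:|\Re\alpha|<\mu\}$. Let $\mu>0$, and let $E<\mu^2$ be real. We call $f$ {\em $E$-silent} if $\tilde f$ vanishes on the part of the quadric $\{\alpha\cdot\alpha=E\}$ inside this tube.

A point of the quadric is a pair of orthogonal vectors $\Re\alpha,\Im\alpha$ with $|\Re\alpha|^2-|\Im\alpha|^2=E$. So this part, with the origin removed if $E=0$, is a connected complex manifold. Consequently the notion does not depend on $\mu$. For $E\neq0$, $f$ is silent if and only if $\tilde f$ vanishes on the totally real sphere $\sqrt E\,S^2$. For $E<0$ this means that $\hat f$ vanishes on the sphere of radius $\sqrt{-E}$. If $f$ is orthogonal to all harmonic polynomials, then it is $0$-silent.

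\begin{lemma}\label{le:rate}
Let $f$ have rate $\mu>0$.

(i) If $k\ge0$, then $R(k^2)f$ has rate $\min(k,\mu)$.

(ii) If $f$ is $E$-silent, then $R(E)f$ has rate $\mu$.
\end{lemma}

{\bf Proof:} By local $C^1$ elliptic estimates and the vanishing on $\{y=0\}$, it suffices to prove exponentially weighted bounds in $L^2$ or $L^\infty$. For (i) they follow from the form of the kernel.

In (ii), $F=\tilde f/(E-\alpha\cdot\alpha)$ is holomorphic in the tube. If $E=0$, the origin is a removable singularity. The denominator is a quadratic polynomial in $\alpha_1$ with leading coefficient $-1$. Hence $|F(\alpha)|$ is at most $\epsilon^{-2}$ times the mean of $|\tilde f|$ over the circle $\alpha+\epsilon e^{i\varphi}e_1$. This is Malgrange's inequality, see \cite[Lemma 8.3]{Ru}. So $F$ is square integrable on the planes $\Re\alpha=const$, locally uniformly in the tube. By Plancherel's theorem $F=\tilde w$, where $e^{\mu'r}w\in L^2$ for all $\mu'<\mu$. Since $(-\Delta+E)w=f$, we have $w=R(E)f$. $\Box$

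\medskip
Next we describe the far field along the nodal set. Rotations in $z$ preserve the class \eqref{class}. Write $x=(x',\ell)$ with $x'=(x_1,x_2)$, and let
$$\mathcal C=\{|x'|\le\ell,\ \ell\ge\ell_0\},\qquad \ell_0\text{ large}.$$

\begin{lemma}\label{le:far}
Let $k\ge0$, and let $h$ have a rate larger than $k$ and not be $k^2$-silent. Put $w=R(k^2)h$. After a rotation in $z$ there is $\tau$ such that, for every $N$,
\begin{equation}\label{far}
w=y\,e^{-kr}\ell^{-\tau}b_\ell(x'/\sqrt\ell)+O(e^{-kr}r^{-N})\quad\text{in }\mathcal C .
\end{equation}
Here $b_\ell$ is smooth. It and each of its derivatives are bounded by a fixed polynomial, uniformly in $\ell$. On $\{y=0\}$ it converges to a nonzero constant as $\ell\to\infty$.

For $w=Q$ and $k=\kappa$ this holds after any rotation in $z$, with $b_\ell$ bounded between two positive constants.
\end{lemma}

{\bf Proof:} In the convolution which defines $w$, the part of $h$ outside the ball of radius $r^{1/4}$ contributes $O(e^{-kr}r^{-\infty})$. Expanding the kernel on that ball, we get an asymptotic series
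$$w\sim e^{-kr}\sum_{i\ge0}r^{-1-i}\phi_i(x/r).$$
Each $\phi_i$ is real analytic on $S^2$, and equals $y$ times a real analytic function of $(|y|^2,z)$.

Let $k>0$. Then $4\pi\phi_0(e)=\tilde h(ke)\not\equiv0$, and the Helmholtz equation gives
$$2ki\,\phi_i=-(\Delta_{S^2}+i(i-1))\phi_{i-1},\qquad i=1,2,\dots$$
There is an integer $l\ge0$ such that $\phi_0=c\,y|y|^{2l}+O(|y|^{2l+3})$, where the function $c$ on $S^2\cap\{y=0\}$ does not vanish identically. If $d=2$ we work only near the pole $e_3$ and choose $l$ there. If $d=1$ we rotate so that $c(e_3)\ne0$. Since $\Delta_y(y|y|^{2j})=2j(2j+d)y|y|^{2j-2}$, induction gives
$$\phi_i=c_i\,c\,y|y|^{2(l-i)}+O(|y|^{2(l-i)+3}),\qquad c_i\ne0,\quad i\le l .$$
In the variable $x'/\sqrt\ell$, every term $r^{-1-i}\phi_i(x/r)/y$ is therefore $\ell^{-2-l}$ times a function with polynomially bounded derivatives. On $\{y=0\}$ only the term $i=l$ has a nonzero limit. This is \eqref{far} with $\tau=l+2$.

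Let $k=0$. Then the series is the multipole expansion, and it does not vanish. Its first nonzero term $r^{-1-i}\phi_i$ is harmonic. Let $\Gamma$ be the quotient of this term by $y$. It is homogeneous, and it solves Laplace's equation in $\R^5\setminus\{0\}$. If $\Gamma$ vanished on an open piece of $\{y=0\}$, the recursion in powers of $|y|^2$ given by this equation would force $\Gamma=0$. So $\Gamma(e_3)\neq0$ after a rotation in $z$, and we take $\tau=i+2$.

Finally, $Q=-R(\omega_0)S(Q)$, and $S(Q)$ has rate $p\kappa$. By \eqref{Qb}, $\phi_0/y$ is strictly positive on $S^2$. $\Box$

\subsection{The nodal set always radiates}
\begin{theorem}\label{th:wall}
Let $w$ and $k$ be as in Lemma \ref{le:far}. Let $j\in\{1,2\}$ and $\mu=(p-j)\kappa+jk$. Suppose that
$$f=c_0\,g(Q)(w/Q)^j+f_1,$$
where $c_0\neq0$ and $f_1$ has a rate larger than $\mu$. Then $f$ is not $E$-silent for any $E<\mu^2$.
\end{theorem}

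{\bf Proof:} Use the coordinates of Lemma \ref{le:far}. For small $s>0$ let $\beta(s)=\sqrt{(\mu-s)^2-E}$, which is smooth and positive up to $s=0$. The function $f$ has rate $\mu$. If it were $E$-silent, then
$$\mathcal T(s)=\int f(x)\,e^{(\mu-s)\ell+i\beta(s)x_1}dx$$
would vanish identically. We show that a derivative $\partial_s^M\mathcal T$ is unbounded as $s\to0$.

Let $\Phi(y)=|y|^{p-1}y$, so that $g(Q)(w/Q)^j=\gamma\Phi(y)(Q/y)^{p-j}(w/y)^j$. Insert the expansions \eqref{far} of $Q$ and $w$, and multiply by a smooth function of $x'/\ell$ supported in $|x'|<\ell$ and equal to $1$ for $|x'|\le\ell/2$. Outside the latter cone, $fe^{\mu\ell}$ decays exponentially. In $\mathcal C$,
$$r-\ell=\frac{|x'|^2}{r+\ell},$$
so $e^{-\mu(r-\ell)}$ has Gaussian decay in $x'/\sqrt\ell$, together with its derivatives. Since $p-j>1$, the errors in \eqref{far} remain of arbitrarily high order. We obtain a number $\tau$ such that, for every $N$,
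$$f\,e^{\mu\ell}=1_{\ell\ge\ell_0}\Phi(y)\,\ell^{-\tau}H_\ell(x'/\sqrt\ell)+O(\<x\>^{-N}).$$
The functions $H_\ell$ are bounded in the Schwartz space of $\R^2$. On $\{y=0\}$ they converge to $b\,e^{-\mu|x'|^2/2}$ with $b\ne0$. Fix an integer $M>\tau$, and then $N>M+4$. The error term contributes $O(1)$ to $\partial_s^M\mathcal T$.

Let $\Psi(y)$ be homogeneous of positive degree and smooth for $y\neq0$. Its Fourier transform is smooth away from the origin. Denote by $\hat\Psi(\beta)$ the value corresponding to $e^{i\beta x_1}$. Multiplication by $H_\ell(x'/\sqrt\ell)$ convolves this transform with an approximate identity of width $\ell^{-1/2}$. Therefore, uniformly for $\beta$ near $\beta(0)$,
\begin{equation}\label{hom}
\int\Psi(y)H_\ell(x'/\sqrt\ell)e^{i\beta x_1}dx'=\ell^{\frac{2-d}2}\Big(\hat\Psi(\beta)\int_{\{y=0\}}H_\ell+O(\ell^{-1/2})\Big),
\end{equation}
where the last integral means $H_\ell(0)$ if $d=2$.

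By homogeneity and symmetry, $\hat\Phi(\beta)=c_p\beta^{-p-d}$, and $c_p=0$ only if the transform of $\Phi$ is supported at the origin. But $\Phi$ is not a polynomial, because $3<p<5$. So $c_p\ne0$.

Now
$$\partial_s^Me^{-s\ell+i\beta(s)x_1}=e^{-s\ell+i\beta(s)x_1}\Big[(-\ell)^M+\sum_{l<M,\ l'\le M}c_{ll'}(s)\,\ell^lx_1^{l'}\Big],$$
with bounded coefficients. Apply \eqref{hom} with $\Psi=x_1^{l'}\Phi$. We get
$$\partial_s^M\mathcal T(s)=\int_{\ell_0}^\infty e^{-s\ell}\ell^{M-\tau+\frac{2-d}2}\big(c\,\beta(s)^{-p-d}+o(1)\big)d\ell+O(1),$$
where $c\neq0$ and $o(1)\to0$ as $\ell\to\infty$, uniformly in $s$. Since $M>\tau$, this is unbounded as $s\to0$. $\Box$

\subsection{Embedded eigenvalues and the golden rule}
For $\sigma>0$ consider the linear system
\begin{equation}\label{linsys}
\xi=-R(\omega_0-\sigma)f,\qquad\zeta=-R(\omega_0+\sigma)h,\qquad\binom fh=\mathbb V\binom\xi\zeta .
\end{equation}

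\begin{lemma}\label{le:emb}
If $\xi,\zeta\in\cH$ solve \eqref{linsys} and $f$ is $(\omega_0-\sigma)$-silent, then $\xi=\zeta=0$.
\end{lemma}

{\bf Proof:} Since $f,h\in Y_0$, the functions $\xi$ and $\zeta$ are bounded. By elliptic regularity they have rate $0$. If they have rate $\mu$, then $f$ and $h$ have rate $\mu+(p-1)\kappa$, and by Lemma \ref{le:rate}(ii) so does $\xi$. Let $k=\sqrt{\omega_0+\sigma}$. After finitely many applications of Lemma \ref{le:rate}(i), $\zeta$ has rate $k$, while $\xi$, $f$ and $h$ have rate $k+(p-1)\kappa$. Thus
$$f=\frac{p-1}2\,g(Q)\,\zeta/Q+f_1,$$
where $f_1$ has a strictly larger rate. By Theorem \ref{th:wall} with $j=1$, $h$ must be $k^2$-silent. The iteration now continues indefinitely, so $\xi$ and $\zeta$ have every rate.

For a function $w$ which, together with $\Delta w$, decays faster than every exponential, we have
$$\|e^{\tau x_1}w\|_{L^\infty_{x_1}L^2}\le\tau^{-1}\|e^{\tau x_1}(-\Delta+E)w\|_{L^1_{x_1}L^2},\qquad\tau>0,\ E\in\R .$$
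Indeed, take the Fourier transform in $(x_2,x_3)$. For every real $E'\neq\tau^2$, the decaying Green function of $-(\partial_1-\tau)^2+E'$ is bounded by $1/\tau$. Since $\mathbb V\in L^1_{x_1}L^\infty$, taking $\tau$ large gives $\xi=\zeta=0$. $\Box$

\medskip
Let $\Sigma=\{\sigma_1,\dots,\sigma_J\}$ be as in Step 2 of the proof of Theorem \ref{th:liou}. A sum of elements of $\Sigma$ belongs to $\Sigma$ if it is at most $2\omega_0$. Consider the system
\begin{equation}\label{sys}
\xi_\sigma=-R(\omega_0-\sigma)f_\sigma,\qquad\zeta_\sigma=-R(\omega_0+\sigma)h_\sigma,\qquad\sigma\in\Sigma .
\end{equation}
Here $f_\sigma$ is the coefficient of $s^\sigma$ in the formal series
\begin{equation}\label{src}
V\sum_\sigma\xi_\sigma s^\sigma+g(Q)\Big(1+\sum_\sigma\frac{\xi_\sigma}Qs^\sigma\Big)^{\frac{p+1}2}\Big(1+\sum_\sigma\frac{\zeta_\sigma}Qs^\sigma\Big)^{\frac{p-1}2},
\end{equation}
and $h_\sigma$ is obtained by exchanging $\xi$ and $\zeta$.

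\begin{theorem}\label{th:fgr}
Let $(\xi_\sigma,\zeta_\sigma)_{\sigma\in\Sigma}$ solve \eqref{sys}, with $|\xi_\sigma|+|\zeta_\sigma|\le C|Q|e^{\sigma r/\kappa_2}$. If $f_\sigma$ is $(\omega_0-\sigma)$-silent for every $\sigma>\omega_0$, then all $\xi_\sigma$ and $\zeta_\sigma$ vanish.
\end{theorem}

{\bf Proof:} By \eqref{par}, all $f_\sigma$ and $h_\sigma$ have a rate larger than $\kappa$. Let
$$\mathcal F=\{\sigma\in\Sigma:\ f_\sigma\text{ is not }(\omega_0-\sigma)\text{-silent}\}\subset(0,\omega_0].$$
Suppose $\mathcal F$ is empty. If the solution were nontrivial, then at the smallest $\sigma$ with $(\xi_\sigma,\zeta_\sigma)\neq0$ the system would reduce to \eqref{linsys}. Lemma \ref{le:emb} excludes this.

Suppose $\mathcal F$ is not empty, and let $\nu=\max\mathcal F$. By Lemma \ref{le:rate}, every $\zeta_\sigma$, and every $\xi_\sigma$ with $\sigma\notin\mathcal F$, has a rate larger than $\kappa$. By \eqref{Qb}, their quotients by $Q$ are bounded. For $\sigma\in\mathcal F$, the function $\xi_\sigma$ has rate $\sqrt{\omega_0-\sigma}$, so for every $\epsilon>0$
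$$|\xi_\sigma/Q|\le C_\epsilon e^{(\varphi(\sigma)+\epsilon)r},\qquad\varphi(\sigma)=\kappa-\sqrt{\omega_0-\sigma}.$$
The function $\varphi$ is strictly convex and $\varphi(0)=0$. Hence $\varphi(\sigma)<\sigma\varphi(\nu)/\nu$ for $0<\sigma<\nu$.

Consequently, every product of total weight $2\nu$ in \eqref{src}, except $(\xi_\nu/Q)^2$, grows at an exponential rate strictly smaller than $2\varphi(\nu)$. This means that
$$f_{2\nu}=\frac{(p+1)(p-1)}8\,g(Q)(\xi_\nu/Q)^2+f_1,$$
where $f_1$ has a rate larger than
$$\mu=p\kappa-2\varphi(\nu)=(p-2)\kappa+2\sqrt{\omega_0-\nu}.$$
Since $\mu>\kappa$, Theorem \ref{th:wall} applies with $j=2$, $w=-\xi_\nu$ and $E=\omega_0-2\nu$. It shows that $2\nu\in\mathcal F$, which contradicts the choice of $\nu$. $\Box$

\begin{thebibliography}{99}
\bibitem{Ba} D. Bambusi, Asymptotic stability of ground states in some Hamiltonian PDEs with symmetry, Comm. Math. Phys. 320 (2013).
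\bibitem{Bl} E. Bl\aa sten, Nonradiating sources and transmission eigenfunctions vanish at corners and edges, arXiv:1803.10917.
\bibitem{BPS} E. Bl\aa sten, L. P\"aiv\"arinta, J. Sylvester, Corners always scatter, Comm. Math. Phys. 331 (2014).
\bibitem{BP} V. Buslaev, G. Perelman, On the stability of solitary waves for nonlinear Schr\"odinger equations, Amer. Math. Soc. Transl. Ser. 2, 164 (1995).
\bibitem{Caz} T. Cazenave, Semilinear Schr\"odinger Equations, Courant Lecture Notes 10, AMS, 2003.
\bibitem{Cu} S. Cuccagna, The Hamiltonian structure of the nonlinear Schr\"odinger equation and the asymptotic stability of its ground states, Comm. Math. Phys. 305 (2011).
\bibitem{CM1} S. Cuccagna, M. Maeda, Revisiting asymptotic stability of solitons of nonlinear Schr\"odinger equations via refined profile method, arXiv:2111.02681.
\bibitem{CM2} S. Cuccagna, M. Maeda, A survey on asymptotic stability of ground states of nonlinear Schr\"odinger equations II, arXiv:2009.00573.
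\bibitem{CM3} S. Cuccagna, M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, arXiv:2404.14287.
\bibitem{CMi} S. Cuccagna, T. Mizumachi, On asymptotic stability in energy space of ground states for nonlinear Schr\"odinger equations, Comm. Math. Phys. 284 (2008).
\bibitem{GS} Z. Gang, I. M. Sigal, Relaxation of solitons in nonlinear Schr\"odinger equations with potential, Adv. Math. 216 (2007).
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, Stability theory of solitary waves in the presence of symmetry I, J. Funct. Anal. 74 (1987).
\bibitem{GNT} S. Gustafson, K. Nakanishi, T.-P. Tsai, Asymptotic stability and completeness in the energy space for nonlinear Schr\"odinger equations with small solitary waves, Int. Math. Res. Not. (2004).
\bibitem{KT} M. Keel, T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998).
\bibitem{Kim} T. Kim, Absence of non-threshold embedded eigenvalues for nonlinear Schr\"odinger equations, arXiv:2610.26111.
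\bibitem{KM} E. Kirr, \"O. M\i zrak, Asymptotic stability of ground states in 3D nonlinear Schr\"odinger equation including subcritical cases, J. Funct. Anal. 257 (2009).
\bibitem{KK} A. I. Komech, A. A. Komech, Global attractor for a nonlinear oscillator coupled to the Klein--Gordon field, Arch. Ration. Mech. Anal. 185 (2007).
\bibitem{Ma} Y. Martel, Asymptotic stability of small standing solitary waves of the one-dimensional cubic-quintic Schr\"odinger equation, Invent. Math. 237 (2024).
\bibitem{MM} Y. Martel, F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, Arch. Ration. Mech. Anal. 157 (2001).
\bibitem{PW} C.-A. Pillet, C. E. Wayne, Invariant manifolds for a class of dispersive, Hamiltonian, partial differential equations, J. Differential Equations 141 (1997).
\bibitem{Ru} W. Rudin, Functional Analysis, 2nd ed., McGraw-Hill, 1991.
\bibitem{Si} I. M. Sigal, Non-linear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions, Comm. Math. Phys. 153 (1993).
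\bibitem{SW1} A. Soffer, M. I. Weinstein, Multichannel nonlinear scattering for nonintegrable equations, Comm. Math. Phys. 133 (1990).
\bibitem{SW2} A. Soffer, M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, Invent. Math. 136 (1999).
\bibitem{T1} T. Tao, A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{T2} T. Tao, A global compact attractor for high-dimensional defocusing non-linear Schr\"odinger equations with potential, arXiv:0805.1544.
\bibitem{TY} T.-P. Tsai, H.-T. Yau, Asymptotic dynamics of nonlinear Schr\"odinger equations: resonance-dominated and dispersion-dominated solutions, Comm. Pure Appl. Math. 55 (2002).
\bibitem{W} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive evolution equations, Comm. Pure Appl. Math. 39 (1986).
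\end{thebibliography}
\end{document}
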